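# The cone angles of toric ALF Ricci-flat metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biquard and Gauduchon determined which members of the Chen–Teo family extend to metrics with conical singularities on a smooth manifold. These metrics are Hermitian and have three fixed points. We give a necessary and sufficient condition for the existence of a toric ALF Ricci-flat metric with prescribed cone angles, for any number of fixed points and without the Hermitian assumption. Apart from an elementary condition at infinity, the only obstruction is an ALE Ricci-flat metric with angles no larger than the prescribed ones on a subchain of invariant spheres. As applications we solve the Hermitian case in closed form, construct exponentially many smooth ALF instantons, and classify those with five fixed points.

## 1. Introduction

Let $v_0,\dots,v_n\in\mathbb Z^2$ satisfy $\det(v_{j-1},v_j)=1$. They define a simply connected noncompact toric 4-manifold $M=M(v_0,\dots,v_n)$ with $n$ fixed points. The circle generated by $v_j$ fixes a surface $\Sigma_j$. For $0<j<n$ this is a sphere of self-intersection $-\kappa_j$, where $v_{j-1}+v_{j+1}=\kappa_jv_j$. The boundary at infinity is a lens space of order $|\det(v_0,v_n)|$, or $S^1\times S^2$ (the AF case). For $k\ge j+2$ put $M_{jk}=M(v_j,\dots,v_k)$. This is a neighbourhood of $\Sigma_{j+1}\cup\dots\cup\Sigma_{k-1}$.

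An *ALF metric* or *ALE metric* will mean a toric Ricci-flat metric with cone singularities along the $\Sigma_j$, in the class specified in §2. ALF includes AF. An ALF metric has a Killing field $T\in\mathbb R^2$ of bounded length, unique up to scale.

### Previous results

- Biquard and Gauduchon [BG1] described the Hermitian ALF metrics by convex piecewise affine functions and classified the smooth ones. In [BG2] they proved that, for $n=3$, such a metric extends with cone singularities to a smooth manifold exactly when its normalized NUT charge is an integer.
- Li and Sun [LS1] and Kunduri and Lucietti [KL] constructed metrics with arbitrary prescribed *rod lengths*. The cone angles are then an output. Li and Sun made all angles equal to $2\pi$ on an infinite sequence of AF manifolds.
- Andersson, Dahl and Nilsson [ADN1] expressed all these metrics by Hankel determinants.
- In the AF case, Aksteiner [Ak] found a convex potential for the cone angles, an existence criterion under comparison hypotheses, and a catalogue for $n\le12$. Convexity gives uniqueness. It was adapted in [ADN2] to classify the smooth instantons with $n=4$.
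- Smooth non-Hermitian, non-AF examples with $n=4,5$ appear in [ADN1, J, DMT].

### New results

Fix $\alpha_0,\dots,\alpha_n>0$. Call an ALE metric on $M_{jk}$ *matching* if its angles along $\Sigma_j,\Sigma_k$ are $2\pi\alpha_j,2\pi\alpha_k$. For $j<i<k$, write $2\pi\alpha_i'$ for its other angles and $l_i$ for its rod lengths.

**Theorem A.** *Let $n\ge2$, $T\neq0$ and $x_j=|\det(v_j,T)|/\alpha_j$. Then $M$ carries an ALF metric, not of Gibbons–Hawking type, with cone angles $2\pi\alpha_j$ and bounded Killing field $T$, if and only if*

**(a)** *$x_0=x_n>x_j$ for $0<j<n$, and*

**(b)** *no matching ALE metric on any $M_{jk}$ has $\alpha_i'\le\alpha_i$ for all $j<i<k$.*

*The metric is unique up to scale. Condition (b) is equivalent to each of the following.*

**(b′)** *No matching ALE metric on any $M_{jk}$ has $\alpha'_i=c\,\alpha_i$ for all $j<i<k$, with a constant $c\le1$.*

**(b″)** *Every $M_{jk}$ with $v_j\ne\pm v_k$ has a matching ALE metric with $\sum_{j<i<k}l_i\log(\alpha'_i/\alpha_i)>0$.*

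*If the ALF metric exists, the inequality in (b″) holds for its own rod lengths.*

Thus both existence and nonexistence have finite-dimensional certificates. Condition (b) does not involve $T$ and passes to subchains. So one such metric on $M$ yields metrics on $M$ and on every $M_{jk}$, for every $T$ allowed by (a).

The Hermitian case is the one in which the polygon with vertices $u_j=v_j/\alpha_j$ crosses the line $\mathbb RT$ once. There the answer has a closed form.

**Theorem B.** *In this case write $u_j=(X_j,Z_j)$ in oriented coordinates with $T$ vertical and $X_n>0$. Put*
$$s_i=\frac{Z_i-Z_{i-1}}{X_i-X_{i-1}},\qquad g_i=\Big(\frac{\det(u_{i-1},u_i)}{X_i-X_{i-1}}\Big)^{1/2}.$$
*The ALF metric exists if and only if $-X_n=X_0<X_1<\dots<X_n$, $\;s_1<\dots<s_n$, and*
$$X_n\sum_{j=1}^{n-1}\frac{s_{j+1}-s_j}{g_j+g_{j+1}}<g_1+g_n .$$

**Theorem C.** *(1) Let $\mathsf a,\mathsf b$ be a basis of $\mathbb Z^2$ and $\mathsf c=-\mathsf a-\mathsf b$. Let $v_1\cdots v_{n-1}$, $n\ge3$, be any word in $\mathsf a,\mathsf b,\mathsf c$ with no two consecutive letters equal. Put $v_0=v_1-v_2$ and $v_n=v_{n-1}-v_{n-2}$, then adjust signs so that $\det(v_{j-1},v_j)=1$. Then $M$ carries a smooth complete ALF Ricci-flat metric. For each $n\ge5$ this gives at least $2^{n-5}$ inequivalent toric manifolds whose end is not AF.*

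*(2) The smooth simply connected toric ALF instantons with five fixed points are the collinear multi-Taub–NUT metrics, the Li–Sun AF family, and, up to scale, exactly two others.*

The new content is the existence criterion, its comparison inequality, and these applications. Convexity and uniqueness are due to [Ak, ADN2] in the settings treated there. Section 4 proves the form needed here, which includes ALE metrics.

## 2. Reduction to chains of vectors

We use the class $\mathcal C_{\rm toric}$ of [ADN1]. Its metrics have global Weyl coordinates $(\rho,z)$. Their harmonic map stays at locally bounded distance from the flat models along the axis. At infinity it converges to the map of Taub–NUT or $\mathbb R^3\times S^1$ (ALF), or of $\mathbb R^4$ (ALE). The class contains the metrics of [BG2] and [LS1], and every smooth simply connected toric instanton with $1\le n<\infty$ fixed points.

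Let $\mathcal P_k$ denote the real polynomials of degree at most $k$, and $[p]_k$ the coefficient of $x^k$. A *configuration* consists of nodes $z_1<\dots<z_n$, weights $w_i>0$, a type $A\in\{0,1\}$, and a degree $0\le d\le n-1+A$. The nodes cut $\mathbb R$ into rods $I_0,\dots,I_n$. Put $l_j=z_{j+1}-z_j$ and $|l|=\sum l_j$. Let $\epsilon_{ij}=1$ for $i\le j$ and $\epsilon_{ij}=-1$ otherwise, and set
$$L_j(p)=\sum_i\epsilon_{ij}w_ip(z_i)-A[p]_{2d-1}.$$
Let $X_j,Z_j$ be the determinants of the form $L_j(p^2)$ on $\mathcal P_{d-1},\mathcal P_d$ in the monomial bases. The vectors $U_j=(X_j,Z_j)$ form the *Hankel chain*.

Our geometric input is the following result, in our sign conventions.

**Theorem** ([ADN1]; see also [ADN2, §2.4]). *Let $\mathcal X,\mathcal Z$ be the same two determinants for the functional*
$$\sum_kw_k\frac{z+i\rho-z_k}{|z+i\rho-z_k|}\,p(z_k)-A[p]_{2d-1}+iA\rho[p]_{2d},$$
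*and put $F=\operatorname{Im}(\bar{\mathcal X}\mathcal Z)/\rho$. For $c>0$, the metric*
$$F^{-1}|\mathcal Z\,d\psi_0-\mathcal X\,d\psi_1|^2+cF\,(d\rho^2+dz^2)$$
*is ALF if $A=1$ and ALE if $A=0$. Every ALF or ALE metric has this form, for either orientation of the torus. The Killing field $\sqrt c\,U_j$ vanishes over $I_j$ and rotates the normal plane with unit speed. For $A=1$ the bounded Killing field is vertical. If all cone angles on $M$ are $2\pi$, the metric is smooth and complete.*

The ALF metrics with $d\in\{0,n\}$ are those of Gibbons–Hawking type. Those with $d=1$ are the Hermitian metrics of [BG1, BG2]; see [LS1].

Heine's formula reads
$$X_j=\sum_{|S|=d}\ \prod_{i\in S}\epsilon_{ij}w_i\prod_{i<k\in S}(z_i-z_k)^2 .$$
For $A=0$, $Z_j$ is the same sum over $|S|=d+1$. Hence, for $0<j<n$,
$$\begin{aligned}&|X_j|\le X_n,\text{ with equality iff }d\in\{0,n\};\\ &\text{if }A=0:\ |Z_j|\le Z_n,\text{ with equality iff }d=n-1.\end{aligned}\tag{1}$$

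A *chain* is a sequence $u_0,\dots,u_n$ in an oriented plane with $\det(u_{j-1},u_j)>0$.

- An *ALF datum* is a chain with a line $\mathbb RT$ such that $|\det(u_0,T)|=|\det(u_n,T)|\neq0$. We fix oriented coordinates with $T$ vertical and $u_n=(1,0)$.
- An *ALE datum* is a chain with $u_0\nparallel u_n$. We use the oriented coordinates with $u_n=(1,1)$ and $u_0=\pm(1,-1)$.

The *degree* of a datum is the number of times its polygon crosses the vertical axis.

We normalize Hankel chains in the same way. For $A=1$, divide by $X_n$ and apply a shear $(X,Z)\mapsto(X,Z+\sigma X)$. For $A=0$, scale the weights so that $Z_n=X_n$, and divide by $X_n$.

By the theorem above, a metric with angles $2\pi\alpha_j$ (and field $T$) exists exactly when the datum $u_j=v_j/\alpha_j$ is a normalized Hankel chain. The unit on the vertical axis of an ALF datum is immaterial, because the homothety $z\mapsto cz$, $w\mapsto c^{1-2d}w$ rescales it.

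**Proposition 1.** *Fix a datum. For each $l\in(0,\infty)^{n-1}$ there is a unique configuration of the same type and degree, up to translation, with rod lengths $l$ and normalized chain of the form $(e^{b_j}u_j)$. Here $b_0=b_n=0$, and $b(l)=(b_1,\dots,b_{n-1})$ depends smoothly on $l$ and on the datum. Moreover $b=\nabla E$ for a convex function $E$. For an ALF datum with $0<d<n$, the Hessian of $E$ is positive definite.*

Theorem A therefore asks when $E$ has a critical point in the open orthant.

## 3. A three-term recurrence

If $d=0$, then $X_j=1$ and $Z_i-Z_{i-1}=2w_i$, and Proposition 1 is immediate. In §§3–4 assume $d\ge1$.

Put $P_j(x)=\det\big(L_j((x-t)t^{a+b})\big)_{0\le a,b<d}$, with $L_j$ acting on $t$. This is the classical determinantal orthogonal polynomial:
$$[P_j]_d=X_j,\qquad L_j(P_jr)=Z_j[r]_d\quad(r\in\mathcal P_d).$$
For $x\in\bar I_j$, $P_j(x)$ is the determinant of the positive definite form
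$$\textstyle\sum_iw_i|x-z_i|\,r(z_i)^2+A[r]_{d-1}^2\quad\text{on }\mathcal P_{d-1}.\tag{2}$$
So $f_i:=P_i(z_i)=P_{i-1}(z_i)>0$, and
$$D_i:=\det(U_{i-1},U_i)=(L_i-L_{i-1})(P_iP_{i-1})=2w_if_i^2>0 .$$

Traversing the polygon $U_0\cdots U_n$ amounts to raising the masses successively from $-w_i$ to $w_i$. The form on $\mathcal P_{d-1}$ then increases from negative to positive definite. Its kernel is at most one-dimensional, since $(X,Z)\ne0$. So the Hankel chain is a chain of degree $d$.

Let $\mu=\sum w_i\delta_{z_i}$ have monic orthogonal polynomials $\pi_k$, and put $\nu_k=\mu(\pi_k^2)$ and $q=\pi_{d-1}/\nu_{d-1}$. Then $X_0=(-1)^dX_n$ and
$$\frac{P_n}{X_n}=\pi_d+Aq,\qquad \frac{P_0}{X_0}=\pi_d-Aq,\qquad \frac{Z_n}{X_n}-\frac{Z_0}{X_0}=2\Big(\nu_d-\frac A{\nu_{d-1}}\Big).\tag{3}$$

Write $\hat r(x)=\sum_iw_ir(z_i)/(x-z_i)$ and $Q_j(x)=\sum_i\epsilon_{ij}w_iP_j(z_i)/(x-z_i)$. For $r\in\mathcal P_d$, orthogonality applied to $(r(x)-r(t))/(x-t)$ gives
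$$rQ_j=AX_j[r]_d+\sum_i\frac{\epsilon_{ij}w_iP_j(z_i)r(z_i)}{x-z_i},\qquad r\hat q=[r]_d+\widehat{rq},\qquad r\hat\pi_d=\widehat{r\pi_d}.\tag{4}$$
Let $\varpi=\prod(x-z_i)$ and $N=n-d-1+A$. By (4) with $r=x^d$, the polynomial $\tilde P_j=\varpi Q_j$ lies in $\mathcal P_N$. Its top coefficient is $X_j$ if $A=1$, and $Z_j$ if $A=0$.

Put $\Phi_j=(P_j,Q_j)$, $\Phi_{-1}=(q,-\hat q)$, $\Phi_{n+1}=(q,\hat q)$, and $W_{jk}=\det(\Phi_j,\Phi_k)$. By (4),
$$W_{jk}=2\sum_{j<i\le k}\frac{w_iP_j(z_i)P_k(z_i)}{x-z_i}\qquad(0\le j<k\le n),$$
and the residues sum to $\det(U_j,U_k)$. Also $W_{-1,0}=X_0$ and $W_{n,n+1}=X_n$. Finally $W_{-1,1}-X_1$ and $W_{n-1,n+1}-X_{n-1}$ are multiples of $1/(x-z_1)$ and $1/(x-z_n)$ respectively.

Set $a_j=-1/W_{j-1,j}$ and $\lambda_j=-a_ja_{j+1}W_{j-1,j+1}$. Cramer's rule gives
$$a_j\Phi_{j-1}+a_{j+1}\Phi_{j+1}=\lambda_j\Phi_j\qquad(0\le j\le n).\tag{5}$$
Here $a_i=(z_i-x)/D_i$ for $1\le i\le n$. Each $\lambda_j$ is affine in $x$, with slopes
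$$\lambda_j'=-\frac{\det(U_{j-1},U_{j+1})}{D_jD_{j+1}}\ \ (0<j<n),\qquad\lambda_0'=-\frac{X_1}{X_0D_1},\qquad\lambda_n'=-\frac{X_{n-1}}{X_nD_n}.\tag{6}$$

Write $\operatorname{Bez}(F,G)(x,x')=\frac{F(x)G(x')-G(x)F(x')}{x-x'}$.

**Lemma 2.** *(i) For $1\le i\le n$ there are bases $(g_{ia})$ of $\mathcal P_{d-1}$ and $(\tilde g_{ia})$ of $\mathcal P_{N-1}$ with*
$$\operatorname{Bez}(P_i,P_{i-1})=D_i\sum_ag_{ia}\otimes g_{ia},\qquad\operatorname{Bez}(\tilde P_i,\tilde P_{i-1})=-D_i\sum_a\tilde g_{ia}\otimes\tilde g_{ia}.$$

*(ii) $\operatorname{Bez}(\pi_d,q)$ is positive definite of size $d$, and $\operatorname{Bez}(\varpi\hat\pi_d,\varpi\hat q)\le0$.*

*(iii) On $I_j$, $j<n$, we have $-1\le Q_{j+1}/Q_j\le P_{j+1}/P_j\le1$. Hence $|\lambda_j(z_j)|\le l_j/D_{j+1}$ for $0<j<n$.*

*Proof.* We use Hermite's criterion. If $F/G$ maps the upper half-plane into its closure, then $\operatorname{Bez}(F,G)\ge0$. If in addition $F,G$ are coprime, its rank is $\max(\deg F,\deg G)$.

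(i) Let $P=P_i-cP_{i-1}$, $\bar P=P_i-\bar cP_{i-1}$ and $Q=Q_i-cQ_{i-1}$. By (4),
$$\operatorname{Im}\big[(x-z_i)\bar PQ\big]=\operatorname{Im}x\Big(A|[P]_d|^2+\sum_{k}\frac{w_k|z_i-z_k|\,|P(z_k)|^2}{|x-z_k|^2}\Big)+D_i\operatorname{Im}c .$$
This is positive when $\operatorname{Im}x,\operatorname{Im}c>0$. So the criterion applies to $P_i/P_{i-1}$ and to $-Q_i/Q_{i-1}$.

The two pairs have maximal degrees $d$ and $N$, because $D_i\ne0$. For coprimality, use $P_{i-1}\tilde P_i-P_i\tilde P_{i-1}=D_i\varpi/(x-z_i)$. A common zero of either pair is a node $z_k$. Since $\tilde P_j(z_k)=\pm w_k\varpi'(z_k)P_j(z_k)$, all four polynomials vanish there. Then $\varpi$ has a double zero, which is false.

(ii) The first kernel is the Christoffel–Darboux kernel of $\mu$. For the second, (4) gives
$$(\pi_d-\bar cq)(\hat\pi_d-c\hat q)=\sum_k \frac{w_k|(\pi_d-cq)(z_k)|^2}{x-z_k}-c,$$
which is nonzero for $\operatorname{Im}x,\operatorname{Im}c>0$.

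(iii) On $I_j$ we have $P_j>0$ and, by (4), $P_jQ_j>0$. By (i), $P_{j+1}/P_j$ increases to $1$ and $Q_{j+1}/Q_j$ decreases to $-1$ as $x\uparrow z_{j+1}$. Their difference is $-W_{j,j+1}/(P_jQ_j)>0$. For the last claim, evaluate (5) at $z_j$. ∎

## 4. Proof of Proposition 1

If $n=d=1$, the last expression in (3) is $-2/w_1$ and the claim is clear. Assume $n\ge2$.

**Step 1: a splitting.** Let $J(x)$ be the symmetric tridiagonal matrix with diagonal $\lambda_0,\dots,\lambda_n$ and off-diagonal $-a_1,\dots,-a_n$. Put $\varphi^\pm(y)=y_n/X_n\pm y_0/X_0$. For the vectors $P=(P_j)$ and $Q=(Q_j)$, equations (3) and (5) say
$$JP=-q\,\varphi^+,\qquad JQ=-\hat q\,\varphi^-,$$
$$\varphi^+(P)=2\pi_d,\quad\varphi^-(P)=2Aq,\quad\varphi^+(Q)=2A\hat q,\quad\varphi^-(Q)=2\hat\pi_d .$$

Let $S_i=\operatorname{diag}(\epsilon_{ij})_j$. Then
$$\eta^{\sf T}S_iJ(t)y-y^{\sf T}S_iJ(t)\eta=2a_i(t)(y_i\eta_{i-1}-y_{i-1}\eta_i).$$
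Hence the forms
$$B_i(y,\eta)=\eta^{\sf T}S_iJ(z_i)y+\tfrac A2\varphi^-(y)\varphi^-(\eta),\qquad B_\infty(y,\eta)=-\eta^{\sf T}J'y$$
are symmetric. Since $J(t)$ is affine in $t$, interpolating between $t=x$ and $t=x'$ gives
$$\begin{aligned}
B_i(P(x),P(x'))&=-\tfrac2{D_i}(x-z_i)(x'-z_i)\operatorname{Bez}(P_i,P_{i-1}),\\
B_i(Q(x),Q(x'))&=-\tfrac2{D_i}(x-z_i)(x'-z_i)\operatorname{Bez}(Q_i,Q_{i-1})\\&\quad+\tfrac A2(\varphi^-\!\otimes\varphi^--\varphi^+\!\otimes\varphi^+)(Q(x),Q(x')),\\
B_\infty(P(x),P(x'))&=-2\operatorname{Bez}(\pi_d,q),\\ B_\infty(Q(x),Q(x'))&=-2\operatorname{Bez}(\hat\pi_d,\hat q).
\end{aligned}$$

Let $V=\mathbb R^{n+1}$ if $A=1$, and $V=\ker\varphi^-$ if $A=0$. It contains the subspaces
$$V^-=\{\ell(P):\ell\in\mathcal P_d^*\},\qquad V^+=\{\ell(\tilde P):\ell\in\mathcal P_N^*,\ \ell(\tilde P_0)=0\}.$$
On $V^+$ we have $\varphi^+=\varphi^-$. By Lemma 2, all the $B_i$ and $B_\infty$ are therefore nonpositive on $V^-$ and nonnegative on $V^+$.

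On either space, $B_i$ vanishes only when $\ell$ is a multiple of evaluation at $z_i$. If this holds for all $i$, then $\ell=0$. (For $N=0$, use $\ell(\tilde P_0)=0$.) So the two spaces are independent, of dimensions $d+1$ and $N$. Thus $V=V^-\oplus V^+$.

**Step 2: the Hessian.** Consider a variation $\delta$ of $(z,w)$ that fixes the directions of the normalized chain. Then $\delta U_j=\beta_jU_j+(0,\sigma X_j)$, with $\beta_0=\beta_n$ and $\delta b_j=\beta_j-\beta_n$.

Put $Y_j=\delta P_j-\beta_jP_j\in\mathcal P_{d-1}$. Since $\varphi^-(Y)=2A\,\delta q$, we have $Y\in V\otimes\mathcal P_{d-1}$. Differentiate (5), using $\delta D_i=(\beta_{i-1}+\beta_i)D_i$:
$$(JY+\delta q\,\varphi^+)_j+(\delta\lambda_j+2\beta_j\lambda_j)P_j=\frac{\delta z_j}{D_j}P_{j-1}+\frac{\delta z_{j+1}}{D_{j+1}}P_{j+1}.$$
The terms with $z_0,z_{n+1}$ are omitted. By (6), $\delta\lambda_j+2\beta_j\lambda_j$ is constant in $x$.

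Let $\eta\in V\otimes\mathcal P_{d-1}$. Multiply by $\eta_j$, apply $L_j$, and sum over $j$. The result is
$$\mathcal B(Y,\eta)=\sum_i\delta z_i\,m_i(\eta),\qquad m_i(\eta)=\frac{(\eta_i-\eta_{i-1})(z_i)}{f_i},\tag{7}$$
where
$$\mathcal B(Y,\eta)=\sum_iw_iB_i(Y(z_i),\eta(z_i))+A\,B_\infty([Y]_{d-1},[\eta]_{d-1}).$$

Lemma 2(i) at $x'=z_i$ gives $P_i-P_{i-1}=2w_if_i(x-z_i)\sum_ag_{ia}(z_i)g_{ia}$. Differentiating $P_i(z_i)=P_{i-1}(z_i)$ therefore gives
$$\beta_{i-1}-\beta_i=m_i(Y)+t_i\delta z_i,\qquad t_i=2w_i\textstyle\sum_ag_{ia}(z_i)^2 .$$
For a second such variation $\delta'$, summation by parts and (7) yield
$$\sum_j\delta b_j\,\delta'l_j=\mathcal B(Y',Y)+\sum_it_i\,\delta z_i\,\delta'z_i .$$
This is symmetric in $\delta,\delta'$.

Split $Y=Y^-+Y^+$, with $Y_j^-=RP_j$ for a linear map $R:\mathcal P_d\to\mathcal P_{d-1}$. For $r\in\mathcal P_{d-1}$ put $Cr=xRr-R(xr)$. By (7),
$$\mathcal B(Y,Y)=\mathcal B(Y^+,Y^+)-\mathcal B(Y^-,Y^-)+2\sum_i\delta z_i\,m_i(Y^-).$$
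Substituting the formulas of Step 1 completes a square:
$$\begin{aligned}\sum_j\delta b_j\,\delta l_j={}&\mathcal B(Y^+,Y^+)-A\,B_\infty([Y^-]_{d-1},[Y^-]_{d-1})\\&+2\sum_{i,a}w_i\big(\delta z_i\,g_{ia}(z_i)-(Cg_{ia})(z_i)\big)^2 .\end{aligned}\tag{8}$$
All three terms are nonnegative.

**Step 3: equality.** Suppose (8) vanishes. Then $(Cr)(z_i)=\delta z_i\,r(z_i)$ for all $r$ and $i$. If $A=1$, then also $R\mathcal P_{d-1}\subset\mathcal P_{d-2}$, so $C\mathcal P_{d-1}\subset\mathcal P_{d-1}$.

Let $A=1$ and $d<n$. If $C1$ had degree $m\ge1$, the degree $d$ polynomial $x^{d-m}C1$ would agree with $C(x^{d-m})\in\mathcal P_{d-1}$ at $n>d$ points. This is impossible. So $\delta z_i$ is independent of $i$, and $\delta l=0$.

Now take any type and degree, and let $\delta z=0$. Then (8) vanishes, and each $Cr$ has more zeros than its degree. So $Rr=r\,R1$, and taking $r=x^d$ gives $R=0$. The same argument, applied to $Y_j^+=\tilde R\tilde P_j$, gives $\tilde Rr=r\,\tilde R1$. Since $\tilde R\tilde P_0=0$, we get $\tilde R=0$. Thus $Y=0$ and all $\beta_j$ are equal. Then $D_i=2w_if_i^2$ gives $\delta w=0$.

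**Step 4: properness.** Fix $z$. Let $\Theta$ send the weights to the arguments $\theta_0<\dots<\theta_n$ of the normalized chain. Its target is the convex set defined by $0<\theta_i-\theta_{i-1}<\pi$ and

- $\theta_n=0$ and $|\theta_0+d\pi|<\pi/2$, if $A=1$;
- $\theta_n=\pi/4$ and $\theta_0=-d\pi-\pi/4$, if $A=0$.

By Step 3, $\Theta$ is a local diffeomorphism. We show that it is proper (compare [ADN1]).

Suppose $\Theta$ converges along a sequence on which each $w_i$ converges in $[0,\infty]$. Let $K_0,K_\infty$ be the sets of indices with limits $0,\infty$. By Heine's formula, $\nu_k$ is comparable to the $(k+1)$-st largest weight. If $A=0$, then $\nu_d=1$. If $A=1$, then $\nu_d-1/\nu_{d-1}$ is bounded by (3). In both cases $|K_\infty|\le d$ and $n-|K_0|\ge d+1-A$.

Each $U_j$ is affine in each weight, so $U_j/\prod_{K_\infty}w_k$ converges to some $\bar U_j$. Heine's formula gives $\bar U_n\neq0$. For $i\notin K_0\cup K_\infty$, the Cauchy–Binet expansion of (2) gives $f_i\ge c\prod_{K_\infty}w_k$, so $\det(\bar U_{i-1},\bar U_i)>0$. For $i\in K_0\cup K_\infty$ we have $\bar U_{i-1}=\pm\bar U_i$.

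Hence all $\bar U_j$ are nonzero. Consecutive limiting directions are independent, so $K_0=K_\infty=\emptyset$.

Thus $\Theta$ is a diffeomorphism. Steps 2 and 3 give the assertions about $E$. ∎

## 5. Dependence of ALE metrics on the outer angles

Let $u_j\nparallel u_k$ with $k\ge j+2$. Apply Proposition 1 to the ALE datum $e^su_j,u_{j+1},\dots,u_{k-1},e^tu_k$. It gives a chain $(e^{b_i}u_i)$ with $b_i=b_i^{jk}(l;s,t)$. Put
$$\Psi_{jk}(l;s,t)=\sum_{j<i<k}l_i\,b^{jk}_i(l;s,t),\qquad\Psi_{jk}(l)=\Psi_{jk}(l;0,0).$$
The functions $b_i^{jk}$ are homogeneous of degree $0$ in $l$. So $\Psi_{jk}$ is the convex potential of this datum. In the notation of Theorem A, $\Psi_{jk}(l)=\sum l_i\log(\alpha_i/\alpha_i')$.

**Lemma 3.** $\ |l|\min(s,t)\le\Psi_{jk}(l;s,t)-\Psi_{jk}(l)\le|l|\max(s,t)$.

*Proof.* Relabel so that $[j,k]=[0,n]$, and vary $s,t$ with the nodes fixed. It suffices to prove
$$\delta\Psi=(z_*-z_1)\,\delta s+(z_n-z_*)\,\delta t,\qquad z_*=\mu(x\pi_d^2)/\nu_d\in[z_1,z_n].\tag{9}$$
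By continuity we may assume that all $X_j\ne0$, since this excludes only finitely many values of $s-t$.

Put $p_j=P_j/X_j$ (equal to $1$ if $d=0$) and $h_j=Z_j/X_j$. Thus $h_n=-h_0=1$. Define $q_j\in\mathcal P_{d-1}$ by $L_j(q_jr)=[r]_{d-1}$ on $\mathcal P_{d-1}$, and put $k_j=p_j'q_j-p_jq_j'$. Orthogonality and the Christoffel–Darboux formula give
$$\delta h_j=\delta L_j(p_j^2),\qquad\delta\log|X_j|=\delta L_j(k_j).$$

Let $G_i=(x-z_i)(p_i-p_{i-1})/(h_i-h_{i-1})$ and $e_i=[G_i]_d$. The functionals $L_i$ and $L_{i-1}$ agree on multiples of $x-z_i$. It follows that $G_i=q_j+e_ip_j$ for both $j=i-1$ and $j=i$. The polynomial
$$\phi_i=(z_i-x)(p_j'G_i-p_jG_i')-p_jG_i=(z_i-x)k_j-p_jq_j-e_ip_j^2$$
is the same for these two values of $j$, and it vanishes at $z_i$. Hence $\delta L_i(\phi_i)=\delta L_{i-1}(\phi_i)$.

The sum $\sum_{0<j<n}\delta L_j(\phi_{j+1}-\phi_j)$ therefore telescopes. Using $L_0=-L_n$ and $\delta h_0=\delta h_n=0$, we obtain
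$$\sum_jl_j\,\delta\log|X_j/X_n|+\sum_ie_i(\delta h_i-\delta h_{i-1})=0.\tag{10}$$

The normalizing linear map varies with eigenvalues $-\delta s$ on $(1,-1)$ and $-\delta t$ on $(1,1)$. With $\sigma=(\delta s-\delta t)/2$, this means
$$\delta\log|X_j/X_n|=\delta b_j-\tfrac12(\delta s+\delta t)+\sigma h_j,\qquad\delta h_j=\sigma(1-h_j^2).$$
Evaluating $(L_i-L_{i-1})(xp_ip_{i-1})=z_i(h_i-h_{i-1})$ by orthogonality gives
$$e_i(h_i^2-h_{i-1}^2)=L_i(xp_i^2)-L_{i-1}(xp_{i-1}^2)-z_i(h_i-h_{i-1}).$$
The sum over $i$ is $2z_*-z_1-z_n+\sum l_jh_j$. Substitution in (10) gives (9). ∎

## 6. Degenerations

Fix a datum and a boundary point $l^0$ of $[0,\infty)^{n-1}$, with $l^0\ne0$ in the ALE case. Call $[j,k]$ a *cluster* if $l^0_{j+1},\dots,l^0_{k-1}$ is a maximal string of zeros. The idea of controlling cone angles as rods degenerate comes from [LS1]. Here the limits can be computed exactly.

**Lemma 4.** *Suppose $u_j\nparallel u_k$ for every cluster. Then there are numbers $b_j^0$, indexed by the uncollapsed rods, with the following properties. They are continuous on the open face containing $l^0$, and $b_0^0=b_n^0=0$. For every $l'\in\mathbb R^{n-1}$ that is positive where $l^0$ vanishes,*
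$$\lim_{\tau\downarrow0}\,b(l^0+\tau l')\cdot l'=\sum_{l_j^0>0}b_j^0\,l_j'+\sum_{\text{clusters}}\Psi_{jk}(l';b_j^0,b_k^0).\tag{11}$$

*Proof.* Group the nodes by their limits $y_c$, and write $z_i=y_c+\tau\zeta_i$. Let $m_c$ be the degree of the ALE datum of group $c$, so $m_c=0$ for a single node.

Delete the interior vectors of each cluster $[j,k]$, and multiply all vectors of index at most $j$ by $(-1)^{m_c}$. This gives a *reduced datum* of the original type and of degree $d'=d-\sum m_c$. Define $b^0$ by applying Proposition 1 to it, with nodes $y_c$.

Put $\Pi=\prod(x-y_c)^{m_c}$ and $\Pi_c=\Pi/(x-y_c)^{m_c}$. For parameters $\omega_i>0$, take $w_i=\tau^{-2m_c}\omega_i/\Pi_c(y_c)^2$. Write $p\in\mathcal P_d$ uniquely as
$$p=\Pi r+\sum_c\tau^{m_c}\,\Pi_c\;r_c\Big(\frac{x-y_c}\tau\Big),\qquad r\in\mathcal P_{d'},\quad r_c\in\mathcal P_{m_c-1}.$$
This change of variables multiplies all $U_j$ by one positive factor. In the new variables $L_j(p^2)$ is polynomial in $\tau$. At $\tau=0$ it equals
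$$\sum_c\sum_{i\in c}\epsilon_{ij}\omega_i\big(r(y_c)\zeta_i^{m_c}+r_c(\zeta_i)\big)^2-A[r^2]_{2d'-1},$$
up to a multiple of $A[r]_{d'}^2$, which only shears the chain.

Regard group $c$ as an ALE configuration $(\zeta_i,\omega_i)$ of degree $m_c$, with Hankel chain $(X^c_j,Z^c_j)$. Let $\bar w_c$ be its norm $\nu_{m_c}$. If the group lies wholly to the left or right of rod $j$, eliminating $r_c$ leaves the mass $\pm\bar w_c$ at $y_c$. It also contributes a determinant factor of sign $(\pm1)^{m_c}$, whose absolute value does not depend on $j$.

So on the uncollapsed rods we obtain the Hankel chain of $(y_c,\bar w_c)$, with the signs above. Inside group $c$ we obtain a fixed multiple of $X_j^ce+Z_j^ce'$, where $e+te'$ is the reduced vector with mass $t$ at $y_c$. This is a linear image of the group's own chain.

At $\tau=0$ the direction map is therefore triangular. The uncollapsed directions depend only on $\bar w$. For fixed $\bar w$, the directions inside group $c$ depend only on the ratios of its weights. Each of these maps is a diffeomorphism by §4.

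The implicit function theorem gives $\omega(\tau)$ realizing the prescribed directions for small $\tau\ge0$. By uniqueness in Proposition 1, $b_j\to b_j^0$ on the uncollapsed rods, and $b_i\to b_i^{jk}(l';b_j^0,b_k^0)$ inside each cluster. ∎

**Lemma 5.** *If $b(l)$ converges along some sequence $l\to l^0$, then $u_j\nparallel u_k$ for every cluster.*

*Proof.* For $d=0$ no two vectors are parallel. Let $d\ge1$ and $z_1=0$. The normalized chains converge, so $D_i/X_n^2$ has a positive limit. By (6) and Lemma 2(iii), the affine functions $X_n^2\lambda_i$, $0<i<n$, have bounded coefficients.

For $x\le-1$, (3) and (4) give $0<P_0Q_0/X_n^2\le A+\nu_d+A/\nu_{d-1}$. The right side is bounded. Indeed, $\nu_d=1$ if $A=0$. If $A=1$, then $\nu_d-1/\nu_{d-1}$ is fixed, and $\nu_d\le\mu(x^2\pi_{d-1}^2)\le|l|^2\nu_{d-1}$.

By Lemma 2(iii) on $I_0$ and the recurrence (5), all $P_aQ_b/X_n^2$ are bounded on $[-2,-1]$. Since $\varpi P_aQ_b\in\mathcal P_n$, they are also bounded on a small circle $\Gamma$ around the limit point of a cluster $[j,k]$.

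For $j<i<k$ we have $X_n^2\lambda_i(z_i)\to0$. So on $\Gamma$, the recurrence (5) converges to the linear relation between the limiting vectors with indices $i-1,i,i+1$. Suppose the $k$-th limiting vector is $c$ times the $j$-th. Then $\Phi_k=(c+o(1))\Phi_j+o(1)\Phi_{j+1}$, and hence
$$(P_kQ_k-c^2P_jQ_j)/X_n^2\to0\quad\text{on }\Gamma .$$
By (4), all residues of this function inside $\Gamma$ are nonnegative, and the residue at $z_k$ is at least $D_k/(2X_n^2)$. This is a contradiction. ∎

**Lemma 6.** *If an ALF datum satisfies (a), there is an $l$ with $b_j(l)>0$ for all $0<j<n$.*

*Proof.* Cut the chain at each nonvertical interior vector. Each block has either one node, or two nodes and a vertical middle vector. Rescale the ends of each block to have $|X|=1$. The blocks become ALF data with degrees $d_c$ summing to $d$. Choose configurations $(\zeta_i,\omega_i)$ for them by Proposition 1.

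In a two-node block of length $\ell$, the two weights have a common value $\omega$. The normalized middle vector has length $(1+\omega\ell)^2/(2\omega)\ge2\ell$. Choose $\ell$ so large that this exceeds the prescribed length.

Now put $y_c=c/\tau$ and $z_i=y_c+\zeta_i$. Define $\Pi,\Pi_c$ as before with exponents $d_c$, and take $w_i=\omega_i/\Pi_c(z_i)^2$. Write
$$p=s\Pi+\sum_c\Pi_c\,r_c(x-y_c),\qquad r_c\in\mathcal P_{d_c-1}.$$
Up to a multiple of $s^2$, which is a shear, $L_j(p^2)$ is analytic at $\tau=0$. Its value there is $\sum_cL_j^c\big((sx^{d_c}+r_c)^2\big)$, where $L^c_j$ is the functional of block $c$.

So at $\tau=0$ we have $X_j=\prod_cX_j^c$ and $Z_j=\sum_cZ_j^c\prod_{c'\ne c}X_j^{c'}$. The chain is the concatenation of the blocks' chains, each scaled and sheared. It has $|X_j|=X_n$ at every cut. Its direction map is the product of those of the blocks, so the implicit function theorem applies again.

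As $\tau\to0$, $b_j$ tends to $\log(x_n/x_j)>0$ at each cut, and to a positive limit at each vertical vector. ∎

## 7. Proof of Theorem A

Call $[j,k]$ *bad* if $u_j\nparallel u_k$ and $\Psi_{jk}(l)\ge0$ for all $l>0$. Condition (b″) says that no subchain is bad. Extend each convex potential to the closed orthant by taking its lower semicontinuous closure.

**Lemma 7.** *Let $c\ge0$. Suppose $E(l)-c|l|$ attains its minimum at a boundary point $l^0$, with $l^0\neq0$ in the ALE case. Then every cluster of $l^0$ is bad.*

*Proof.* The function $E$ has a subgradient at $l^0$. By [R, Theorem 25.6], its subdifferential there is the closed convex hull of the limits of gradients, plus the normal cone. So $\nabla E$ converges along some sequence tending to $l^0$. By Lemma 5, Lemma 4 applies.

Convexity and minimality show that (11) is at least $c\sum l_j'$. The entries of $l'$ on the uncollapsed rods are arbitrary, so $b_j^0=c$ whenever $l_j^0>0$. Scaling the clusters separately gives $\Psi_{jk}(l';b_j^0,b_k^0)\ge c|l'|$ on each cluster. Since $b_j^0,b_k^0\in\{0,c\}$, Lemma 3 gives $\Psi_{jk}(l')\ge0$. ∎

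**Equivalence of (b), (b′), (b″).** Suppose $b^{jk}(l^1;0,0)\ge0$ componentwise. Convexity and homogeneity give $\Psi_{jk}(l)\ge b^{jk}(l^1;0,0)\cdot l\ge0$. So (b″) implies (b). Clearly (b) implies (b′).

Suppose (b″) fails, and take a shortest bad subchain. Let $c\ge0$ be the minimum of $\Psi_{jk}$ on the closed simplex $|l|=1$, attained at $l^0$. Then $l^0$ minimizes $\Psi_{jk}-c|l|$ on the orthant. If $l^0$ were a boundary point, Lemma 7 would give a shorter bad subchain. So $l^0$ is interior, and all $b_i^{jk}(l^0;0,0)$ equal $c$. That is, $\alpha_i'=e^{-c}\alpha_i$, and (b′) fails.

**Sufficiency.** Assume (a) and (b).

First, $0<d<n$. If $d=0$ or $d=n$, the whole chain is an ALE datum of degree $0$ or $n-1$. In its ALE coordinates, $T$ is vertical or horizontal respectively. By the equality cases in (1), a matching ALE chain has $|\det(u_j',T)|=x_0$ for all $j$. Then (a) contradicts (b).

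By Lemma 6, $E$ lies above an affine function with positive coefficients. So it attains its minimum on the closed orthant. By Lemma 7 with $c=0$, the minimizer is interior. There $b=0$, which gives the metric. Strict convexity gives uniqueness.

**Necessity.** Let $0<d<n$ and $b(l)=0$. Condition (a) follows from (1).

Fix $[j,k]$ with $u_j\nparallel u_k$. For $y\in[z_{j+1},z_k]$, let $l^0(y)$ be obtained by moving $z_{j+1},\dots,z_k$ to $y$ and keeping the other nodes fixed. Put $s(y)=b_j^0$ and $t(y)=b_k^0$. These are continuous by Lemma 4.

Along the segment from $l^0(y)$ to $l$, the derivative of $E$ increases strictly to $0$. So (11) gives
$$\Psi_{jk}(l;s,t)-s\,(y-z_{j+1})-t\,(z_k-y)<0 .$$
By Lemma 3,
$$\Psi_{jk}(l)<s\,(y-z_{j+1})+t\,(z_k-y)-(z_k-z_{j+1})\min(s,t).$$
The right side vanishes for a suitable $y$:

- If $t\le s$ at $y=z_{j+1}$, take that point.
- If $s\le t$ at $y=z_k$, take that point.
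- Otherwise $s-t$ changes sign, and we take a point where $s=t$.

Hence $\Psi_{jk}(l)<0$. This is (b″) for the metric's own rod lengths. ∎

## 8. The Hermitian case

*Proof of Theorem B.* The conditions are invariant under shears and under positive rescalings of the two axes. So we may allow any $A>0$ in the definition of $L_j$.

For $d=1$, the $P_j$ are the affine pieces of the Biquard–Gauduchon function $f(z)=A+\sum w_i|z-z_i|$, and the $X_j$ are its slopes. Hence $X_i-X_{i-1}=2w_i$ and $g_i=f(z_i)$.

The $i$-th edge of the chain lies on the line $Z=s_iX-g_i^2$. Therefore
$$(s_{j+1}-s_j)X_j=g_{j+1}^2-g_j^2=X_jl_j(g_j+g_{j+1}).$$
Using continuity in $w$ when $X_j=0$, we obtain
$$w_i=\frac{X_i-X_{i-1}}2,\qquad l_j=\frac{s_{j+1}-s_j}{g_j+g_{j+1}},\qquad 2A=g_1+g_n-X_n|l| .\tag{12}$$
This proves necessity.

Conversely, under the stated conditions (12) defines positive $w,l,A$. The resulting $f$ has slopes $X_j$. It satisfies $f(z_{j+1})-f(z_j)=g_{j+1}-g_j$ and $f(z_1)+f(z_n)=g_1+g_n$, so $f(z_i)=g_i$. Its Hankel chain has the prescribed $X_j$, $g_i$ and $s_{j+1}-s_j$. So it equals the given chain up to a shear. ∎

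*Relation to [BG2].* Any Hankel chain can be rescaled to $v_j=\alpha_jU_j$ with $\det(v_{j-1},v_j)=1$. The remaining freedom multiplies the odd-indexed $\kappa_j$ by a positive constant and divides the even-indexed ones by it. The metric extends to a smooth manifold exactly when some choice makes all $\kappa_j$ integers. For $n=3$ this says that $\kappa_1\kappa_2-1$, the normalized NUT charge, is an integer. That is the criterion of [BG2]. Theorem B determines which integers and which angles occur, for every $n$.

## 9. Smooth instantons

Now let all $\alpha_j=1$. Condition (b) for $k=j+2$ says $|\kappa_i|\le1$, a restriction known from [LS2].

Assume this restriction, and suppose $[j,k]$ violates (b). Its ALE degree cannot be $0$. If it were, the first coordinates of the $v_i$ would lie in $(0,1]$, and $\kappa_i\ge2$ would hold at an interior minimum. Likewise degree $k-j-1$ would give some $\kappa_i\le-2$, using the second coordinates. By (1), it follows that
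$$v_{j+1},\dots,v_{k-1}\in\operatorname{int}\operatorname{conv}(\pm v_j,\pm v_k).\tag{13}$$
Lattice points in a parallelogram determined by the end are also used in [ADN3].

*Proof of Theorem C(1).* These chains have $|\kappa_i|\le1$. They have $|\det(v_j,v_k)|\le2$, except that $|\det(v_0,v_n)|$ may equal $3$. The open parallelogram in (13) contains no nonzero lattice point for determinant $1$ or $2$. For determinant $3$ it contains one opposite pair, and so it cannot contain both $v_1$ and $v_2$. Thus (b) holds.

If $v_0\ne\pm v_n$, they are two of $\mathsf a-\mathsf b$, $\mathsf b-\mathsf c$, $\mathsf c-\mathsf a$, up to sign. Let $T$ be the third. Then $x_0=x_n=3$, and $x_j\le2$ for the other $j$.

If $v_0=\pm v_n$, we may suppose that both are $\pm(\mathsf a-\mathsf b)$. Choose $T$ so that $\det(\cdot,T)$ takes the values $p,\ p-1,\ 1-2p$ on $\mathsf a,\mathsf b,\mathsf c$, with $0<p<1$. In both cases (a) holds, and Theorem A applies.

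There are $2^{n-3}$ words up to permutation of the letters, and they are distinguished by $|\kappa_2|,\dots,|\kappa_{n-2}|$. At least one of the two choices for the last letter gives $v_n\ne\pm v_0$. Reversal identifies words at most in pairs. This leaves at least $2^{n-5}$. ∎

*Proof of Theorem C(2).* The smooth metrics of Gibbons–Hawking type are the multi-Taub–NUT metrics. For the others $|\kappa_i|\le1$. Condition (a) forbids an interior $v_j$ from being parallel to $v_0$ or $v_5$. So $\kappa_1,\kappa_4\ne0$ and $\kappa_1\kappa_2,\ \kappa_3\kappa_4\neq1$. Up to reversal and orientation, six chains remain.

| $\kappa$ | $\lvert\det(v_0,v_5)\rvert$ | word |
|---|---|---|
| $(1,0,0,1)$ | 0 | $\mathsf{abab}$ |
| $(1,-1,0,-1)$ | 3 | $\mathsf{abcb}$ |
| $(1,-1,-1,1)$ | 3 | $\mathsf{abca}$ |
| $(1,-1,0,1)$ | 1 | |
| $(1,0,0,-1)$ | 2 | |
| $(1,-1,1,-1)$ | 5 | |

In the first row, (a) is exactly $0<p<1$. This is the Li–Sun family.

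In the other rows, $x_0=x_5$ forces $T\parallel v_0\pm v_5$. For determinant $3$, one choice is the $T$ used above. The other is parallel to a letter and violates (a). So each of these two rows gives exactly one metric up to scale.

For determinant $1$ or $2$, the vector $T=(v_0\pm v_5)/|\det(v_0,v_5)|$ is integral and $x_0=1$. So (a) fails.

It remains to exclude the last row. It satisfies (a), and we show that it violates (b). In ALE coordinates its chain is
$$(1,-1),\quad\tfrac15(4,-2),\quad\tfrac15(-1,3),\quad\tfrac15(-3,-1),\quad\tfrac15(-2,-4),\quad(1,1).\tag{14}$$

Take positive $a_1,a_2,c_1,c_2$ with sum $1$ and with $p=\sqrt{c_1c_2}>r=\sqrt{a_1a_2}$. Consider the configuration with $A=0$, $d=2$ and
$$z=(-p-r,\ r-p,\ 0,\ p-r,\ p+r),$$
$$w\propto\big(a_1c_1(p-r)^2,\ a_1c_2(p+r)^2,\ 8p^2r^2,\ a_2c_1(p+r)^2,\ a_2c_2(p-r)^2\big).$$
The Heine terms of the pairs $12,13,\dots,45$, in lexicographic order, are proportional to
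$$a_1^2,\ \ 2a_1c_1,\ \ c_1^2,\ \ (p-r)^2,\ \ 2a_1c_2,\ \ (p+r)^2,\ \ c_2^2,\ \ 2a_2c_1,\ \ 2a_2c_2,\ \ a_2^2 .$$
These sum to $1$. With $k=c_1+c_2$ and $\eta=a_2-a_1$, the normalized chain has
$$X_1=1-2(a_1+c_1)^2-2(p-r)^2,\qquad X_2=(k+\eta)^2-2k^2,$$
$$X_4=1-2(a_2+c_2)^2-2(p-r)^2,\qquad X_3=(k-\eta)^2-2k^2 .$$
The product $w_iw_{6-i}\varpi'(z_i)^2$ is independent of $i$. Passing to complementary subsets in Heine's formula therefore gives $Z_j=(-1)^{5-j}X_{5-j}$.

Choose $k=0.7$ and $\eta=(\sqrt5-2)k$. Then $X_3=3X_2$ and $X_2=(4-2\sqrt5)k^2<-1/5$. Also $a_1=0.0673\ldots$ and $r=0.1251\ldots$

The quantity $X_1+2X_4$ equals $-0.057\ldots$ at $c_1=0.07$, and $0.084\ldots$ at $c_1=0.1$. So it vanishes at some $c_1$ in between. On that interval $p\ge0.21>r$, and $X_1-X_4=2-4(a_1+c_1)>6/5$.

Each interior vector of this ALE chain is thus a multiple, by a factor greater than $1$, of the corresponding vector in (14). So (b) fails, and this manifold carries no smooth ALF metric. ∎
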